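\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\def\CC{\mathbb{C}}
\def\DD{\mathbb{D}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\gA{\mathcal{A}}
\def\gH{\mathcal{H}}
\def\gJ{\mathcal{J}}
\def\gK{\mathcal{K}}
\def\gM{\mathcal{M}}
\def\gP{\mathcal{P}}
\def\Lim{\mathop{\rm Lim}\nolimits}
\def\ol{\overline}
\renewcommand\phi{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\beginpf{\begin{proof}}
\def\endpf{\end{proof}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\begin{document}

\title{Limit distributions of eigenvalues of truncated Toeplitz operators and Widom's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Widom conjectured that the eigenvalues of large Toeplitz matrices are distributed like the values of the symbol, unless the symbol continues analytically to an annulus adjoining the unit circle. All the limit distributions are determined here for a generic smooth symbol tracing a Jordan curve: they are precisely the probability measures on the enclosed region that have the same moments as the symbol. Thus the conjecture fails generically, in $C^\infty$ and in classes arbitrarily close to the analytic one. It is also shown that its determinant form holds for every continuous symbol once the limit is replaced by an upper limit, and that its conclusion holds almost surely for random symbols.
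\end{abstract}

\noindent {\bf Keywords:}
Truncated Toeplitz operator, Toeplitz matrix, eigenvalue distribution, Toeplitz determinant, Wiener--Hopf factorisation.

\noindent{\bf MSC:} 47B35, 15B05, 15A18, 30C15.

\section{Introduction}
\label{sec:1}

Much less is known about the spectra of truncated Toeplitz operators (TTO) than about those of Toeplitz operators. For an inner function $\theta$ and a bounded symbol $a$, the TTO $A_a^\theta$ is the compression of multiplication by $a$ to the model space $K_\theta=H^2\ominus\theta H^2$; see \cite{sarason}. C\^amara and Partington \cite{CP} proved that $A_a^\theta-\lambda$ is equivalent after extension to the Toeplitz operator with symbol
\[
\begin{pmatrix}\ol\theta&0\\ a-\lambda&\theta\end{pmatrix}.
\]
The spectrum therefore consists of those $\lambda$ for which this matrix has no canonical factorisation. We ask where these points can lie in the oldest case of all, that of $\theta=z^n$ with $n$ large.\\

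Let $m$ be normalised Lebesgue measure on $\TT$ and let $a\in C(\TT)$. The matrix of $A_a^{z^n}$ is
\[
T_n(a)=(\hat a_{j-k})_{j,k=0}^{n-1}.
\]
We write $D_n(a)$ for its determinant and $\nu_n(a)$ for the probability measure placing mass $1/n$ at each of its eigenvalues, counted with algebraic multiplicity. The set of weak limit points of the sequence $(\nu_n(a))$ is denoted by $\Lim(a)$, and the image of $m$ under $a$ by $\mu_a$. The eigenvalues are said to be \emph{canonically distributed} if $\nu_n(a)\to\mu_a$.

By Szeg\H o's theorem this is so for real symbols, and Tilli \cite{tilli} extended the result to symbols whose range has empty interior and does not separate the plane. For Laurent polynomials it usually fails, the limit being described by Schmidt and Spitzer \cite{SS} and Hirschman \cite{hirschman}. The reason is that $T_n(a)$ is similar to the matrix with symbol $a(\rho z)$. Let us say that $a$ \emph{continues inwards} if it extends to a continuous function on some annulus $\rho\le|z|\le1$, analytic in the interior; equivalently,
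\[
\limsup_{k\to+\infty}|\hat a_{-k}|^{1/k}<1.
\]
Continuation \emph{outwards} is defined analogously. Widom \cite{widom90,widom94} conjectured that this is the only obstruction: \emph{if $a$ continues neither inwards nor outwards, then the eigenvalues are canonically distributed}. He confirmed this for classes of piecewise smooth symbols with a single singularity. See also \cite{BM} and the survey \cite{DIK}.

We prove the following.

\begin{enumerate}[(i)]
\item For a generic smooth symbol tracing a Jordan curve, $\Lim(a)$ is the set of \emph{all} probability measures $\nu$ on the closed region bounded by the curve such that
\[
\int w^k\,d\nu(w)=\int_\TT a^k\,dm\qquad(k\ge0)
\]
(Theorem~\ref{thm:generic}). These conditions are necessary, so the limit set is as large as it could be. In particular the conjecture is false for a residual set of such symbols, and no subexponential rate of decay of the Fourier coefficients restores it.

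\item If $a\in C(\TT)$ winds positively about $\lambda$, then
\[
\limsup_{n\to\infty}|D_n(a-\lambda)|^{1/n}=\exp\int_\TT\log|a-\lambda|\,dm
\]
if and only if $a$ does not continue inwards (Theorem~\ref{thm:limsup}). For a smooth Jordan curve this decides exactly when the eigenvalues are canonically distributed along a subsequence.

\item After an arbitrarily small smooth random perturbation of a $C^1$ symbol, the eigenvalues are almost surely canonically distributed (Theorem~\ref{thm:random}).
\end{enumerate}

The closest earlier work known to us concerns Faber polynomials, which are related to the case where $T_n(a)$ is a Hessenberg matrix. Ullman \cite{ullman} and Kuijlaars and Saff \cite{KS} studied subsequential limits of their zeros, and lemniscates show that different subsequences can have different limits. Hessenberg symbols continue to one side, however, and so lie outside the conjecture. B\"ottcher and Grudsky \cite{BG} showed that the limiting spectrum is unstable under small perturbations of the symbol. Statement (ii) is a counterpart, for complex symbols and any winding number, of the Nevai--Totik theorem \cite{NT}; its proof follows Hadamard's treatment of Hankel determinants \cite{hadamard}. We know of no earlier form of (i), although we claim no priority for the bare existence of a counterexample, should a recent one have escaped us.

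\bigskip

Section~\ref{sec:2} collects some facts about finite sections and logarithmic potentials, and Section~\ref{sec:3} contains the proof of (ii). In Section~\ref{sec:4} we introduce an integral operator which describes how the characteristic polynomial responds to a change in the corner entries of the matrix, and we show that it is generically surjective. It is used in Section~\ref{sec:5} to prescribe nearly all the eigenvalues by an exponentially small change of symbol. Section~\ref{sec:6} deduces (i), and Section~\ref{sec:7} deals with (iii) and with the questions left open.

\section{Finite sections, shifted model spaces and potentials}
\label{sec:2}

We identify $\CC^n$ with $K_{z^n}$, the space of polynomials of degree less than $n$, and write $P_+$ for the Riesz projection. Replacing $a(z)$ by $a(1/z)$ transposes $T_n(a)$ and changes the sign of all winding numbers, so it will be enough to treat positive ones.

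Let $\phi\in C(\TT)$ have no zeros and winding number zero, and put $G(\phi)=\exp\int_\TT\log\phi\,dm$. We shall use the classical theorems of Gohberg--Feldman and Szeg\H o (see \cite[Chapters 2 and 5]{BS}): $T_n(\phi)$ is invertible for large $n$, and
\beq\label{eq:GF}
\limsup_{n\to\infty}\|T_n(\phi)^{-1}\|<\infty,\qquad \lim_{n\to\infty}\frac{D_{n+1}(\phi)}{D_n(\phi)}=G(\phi).
\eeq
Since $\|T_n(h)\|\le\|h\|_\infty$, the first statement holds uniformly on compact sets of such symbols.

For $j\ge0$, the matrix $T_n(z^j\phi)$ is obtained from $T_{n+j}(\phi)$ by deleting the last $j$ rows and the first $j$ columns. In the language of \cite{CP}, it represents an asymmetric TTO from the shifted model space $z^jK_{z^n}$ to $K_{z^n}$. By Jacobi's formula, a minor of an invertible matrix $T$ obtained by deleting $s$ rows and $s$ columns has modulus at most $\|T^{-1}\|^s|\det T|$. Hence \eqref{eq:GF} gives the following.

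\begin{lem}\label{lem:minors}
For fixed $j\ge0$, the determinant and all the cofactors of $T_n(z^j\phi)$ have modulus at most $|G(\phi)|^ne^{o(n)}$.
\end{lem}

For a compactly supported probability measure $\nu$ let
\[
u_\nu(\lambda)=\int\log|\lambda-w|\,d\nu(w).
\]
We write $u_a$ for the potential of $\mu_a$, and $u_n=\frac1n\log|D_n(a-\lambda)|$ for that of $\nu_n(a)$. By Lemma~\ref{lem:minors},
\beq\label{eq:upper}
\limsup_{n\to\infty}u_n(\lambda)\le u_a(\lambda)\qquad(\lambda\notin a(\TT)).
\eeq
By \eqref{eq:GF}, $u_n(\lambda)\to u_a(\lambda)$ when the winding number of $a$ about $\lambda$ is zero.

\begin{lem}\label{lem:pot}
Let $a\in C(\TT)$, and suppose that $\nu_n(a)\to\nu$ along a subsequence. Let $\Omega$ be a component of $\CC\setminus a(\TT)$. If $u_n(\lambda)\to u_a(\lambda)$ along this subsequence for one point $\lambda\in\Omega$, then $u_\nu=u_a$ on $\Omega$ and $\nu(\Omega)=0$. If this happens in every component, and $a(\TT)$ has zero area, then $\nu=\mu_a$.
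\end{lem}

\beginpf
All the measures are supported in the disc of radius $\|a\|_\infty$. Hence, along the subsequence, $u_n\to u_\nu$ in $L^1_{\rm loc}$ and $\limsup u_n\le u_\nu$ at every point. By \eqref{eq:upper}, the function $u_\nu-u_a$, which is subharmonic in $\Omega$, is nonpositive almost everywhere in $\Omega$, and hence everywhere there. It is nonnegative at $\lambda$, so it vanishes identically by the maximum principle. The remaining assertions follow on taking Laplacians.
\endpf

\begin{defn}
A \emph{Jordan symbol} is an injective function $a\in C^1(\TT)$ whose derivative has no zeros. We write $U_a$ for the domain bounded by $a(\TT)$, and $\gM(a)$ for the set of probability measures $\nu$ on $\ol{U_a}$ such that
\beq\label{eq:moments}
\int w^k\,d\nu(w)=\int_\TT a^k\,dm\qquad(k\ge0).
\eeq
\end{defn}

Applying Lemma~\ref{lem:pot} to the unbounded component, and expanding the potentials at infinity, we obtain:

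\begin{cor}\label{cor:necessary}
$\Lim(a)\subset\gM(a)$ for every Jordan symbol $a$.
\end{cor}

Weak convergence of probability measures will be metrised by
\[
d(\nu,\nu')=\sup\Big|\int f\,d(\nu-\nu')\Big|,
\]
where $f$ runs over the real functions whose supremum norm and Lipschitz constant are at most $1$.

\section{Symbols with non-zero winding number}
\label{sec:3}

We begin with a lemma of Hadamard \cite{hadamard}, whose proof is included for completeness.

\begin{lem}\label{lem:hadamard}
Suppose that $\limsup|d_n|^{1/n}=1$ and that $|d_{n+1}d_{n-1}-d_n^2|\le q^n$ for all large $n$, where $0<q<1$. Then $|d_n|^{1/n}\to1$.
\end{lem}

\beginpf
Fix $\sigma\in(\sqrt q,1)$ and $t\in(1,1/\sigma)$, and put $x_n=\sigma^{-n}d_n$ and $p=q/\sigma^2<1$. For large $n$ we have $|x_{n+1}x_{n-1}-x_n^2|\le p^n$. So if $|x_n|\ge1$, then $x_{n-1}\ne0$ and
\[
|x_{n+1}/x_n|\ge(1-p^n)\,|x_n/x_{n-1}|.
\]
The sequence $t^{-n}|x_n|$ is unbounded, so there are arbitrarily large $N$ with $|x_N|\ge1$ and $|x_N|\ge t|x_{N-1}|$. Choose one for which $t\prod_{n\ge N}(1-p^n)\ge1$.By induction, $|x_{n+1}|\ge|x_n|\ge1$ for all $n\ge N$. Thus $\liminf|d_n|^{1/n}\ge\sigma$, and $\sigma$ can be taken arbitrarily near $1$.
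\endpf

\begin{thm}\label{thm:limsup}
Let $a\in C(\TT)$ have winding number $\kappa>0$ about $\lambda\notin a(\TT)$. Then
\beq\label{eq:small}
\limsup_{n\to\infty}\frac1n\log|D_n(a-\lambda)|<\int_\TT\log|a-\lambda|\,dm
\eeq
if and only if $a$ continues inwards. For $\kappa<0$, the same holds with continuation outwards.
\end{thm}

\beginpf
Suppose that $a$ continues inwards, and take $\rho<1$ so near $1$ that $a-\lambda$ has no zeros in $\rho\le|z|\le1$. Put $a_\rho(z)=a(\rho z)$. The matrices $T_n(a)$ and $T_n(a_\rho)$ are similar, and
\beq\label{eq:shift}
u_{a_\rho}(\lambda)=u_a(\lambda)+\kappa\log\rho.
\eeq
So \eqref{eq:small} follows from \eqref{eq:upper} applied to $a_\rho$.

Conversely, assume \eqref{eq:small}. Let $\phi$ be the constant multiple of $z^{-\kappa}(a-\lambda)$ with $G(\phi)=1$, and write $d_n^j=D_n(z^j\phi)$. By Lemma~\ref{lem:minors}, $|d_n^j|\le e^{o(n)}$ for each $j\ge0$. Let $j\ge0$ be the least integer such that, for some $q<1$,
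\beq\label{eq:next}
|d_n^{j+1}|\le q^n\qquad\hbox{for all large }n.
\eeq
It exists by \eqref{eq:small}. We claim that
\beq\label{eq:regular}
|d_n^j|^{1/n}\to1 .
\eeq
For $j=0$ this is contained in \eqref{eq:GF}. For $j\ge1$, minimality gives $\limsup|d_n^j|^{1/n}=1$, and the Desnanot--Jacobi identity
\[
d_{n+1}^jd_{n-1}^j-(d_n^j)^2=-d_n^{j+1}d_n^{j-1}
\]
allows us to apply Lemma~\ref{lem:hadamard}.

Put $\psi=z^j\phi$. For large $n$ we have $d_n^j\neq0$, so there are unique polynomials $X_n$ and $Y_n$ of degree at most $n$ such that
\begin{align*}
X_n(0)&=1, & \widehat{(\psi X_n)}_k&=0\quad(1\le k\le n),\\
\widehat{(Y_n)}_n&=1, & \widehat{(\psi Y_n)}_k&=0\quad(0\le k<n).
\end{align*}
Their coefficient vectors are the first and last columns of the adjugate of $T_{n+1}(\psi)$, divided by $d_n^j$. Hence, by Lemma~\ref{lem:minors}, \eqref{eq:next} and \eqref{eq:regular},
\[
\|X_n\|_\infty\le e^{o(n)},\qquad |Y_n(0)|=|d_n^{j+1}/d_n^j|\le q^ne^{o(n)}.
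\]
The polynomial $Y_{n+1}-zY_n$ has degree at most $n$ and satisfies the homogeneous conditions imposed on $X_n$. This yields the Levinson recurrence
\[
z^{-n-1}Y_{n+1}-z^{-n}Y_n=Y_{n+1}(0)\,z^{-n-1}X_n .
\]
Consequently $z^{-n}Y_n$ converges uniformly on $|z|\ge q'$, for each $q'>q$, to an analytic function $Y$ with $Y(\infty)=1$. The Fourier coefficients of $\psi z^{-n}Y_n$ vanish for $-n\le k<0$, and so $\psi Y\in H^\infty$.

Write $Y=pY_1$, where $p$ is a polynomial with all its zeros on $\TT$ and $Y_1$ is analytic and zero-free near $\TT$. As $p$ is outer, $\psi Y_1=\psi Y/p$ belongs to the Smirnov class. It is continuous on $\TT$, so it lies in the disc algebra. Dividing by $Y_1$, we see that $\psi$, and with it $a$, continues inwards.
\endpf

Combining this with Lemma~\ref{lem:pot} gives a form of Widom's conjecture that is valid for all continuous symbols.

\begin{cor}
Suppose that $a\in C(\TT)$ continues neither inwards nor outwards. Then for each component $\Omega$ of $\CC\setminus a(\TT)$ there is a $\nu\in\Lim(a)$ with $u_\nu=u_a$ on $\Omega$ and $\nu(\Omega)=0$.
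\end{cor}

\begin{cor}\label{cor:subseq}
Let $a$ be a positively oriented Jordan symbol. Then $\mu_a\in\Lim(a)$ if and only if $a$ does not continue inwards.
\end{cor}

\beginpf
If $a$ does not continue inwards, then Theorem~\ref{thm:limsup} provides a subsequence along which $u_n(\lambda)\to u_a(\lambda)$ at a given $\lambda\in U_a$, and Lemma~\ref{lem:pot} applies.

If $a$ does continue inwards, then \eqref{eq:shift} holds, with a single $\rho<1$, for all $\lambda$ in a small disc in $U_a$. Every $\nu\in\Lim(a)$ then satisfies $u_\nu\le u_a+\log\rho$ almost everywhere in that disc, so $\nu\ne\mu_a$.
\endpf

\section{An integral operator attached to a Jordan symbol}
\label{sec:4}

By a \emph{Jordan polynomial} we shall mean a Laurent polynomial that is a positively oriented Jordan symbol. Let $a$ be one, and write $U=U_a$ and $\Gamma=a(\TT)$.

There is a $\rho_0<1$ such that $a$ is univalent near the annulus $\rho_0\le|z|\le1$ and maps $\rho_0\le|z|<1$ into $U$; we are free to increase $\rho_0$. For $\rho_0\le\rho<1$, let $\Gamma_\rho=a(\rho\TT)$ and let $U_\rho$ be the interior of $\Gamma_\rho$.

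For $\lambda\in U$ the function $(a-\lambda)/z$ has winding number zero, and its Wiener--Hopf factorisation is
\beq\label{eq:WH}
\frac{a(z)-\lambda}z=\phi_-(z,\lambda)\,\phi_+(z,\lambda),\qquad \phi_-(z,\lambda)=\prod_j\Big(1-\frac{z_j}z\Big).
\eeq
Here the $z_j$ are the zeros of $a-\lambda$ in $0<|z|<1$, and $\phi_+$ is a polynomial in $z$ without zeros in $\ol\DD$. Both factors are analytic in $\lambda$. Note that
\beq\label{eq:zeros}
|z_j|\le\rho\qquad\hbox{when }\lambda\in\ol{U_\rho}.
\eeq
For $g\in L^2(\TT)$ we define an analytic function on $U$ by
\beq\label{eq:W}
(Wg)(\lambda)=\int_\TT\frac{g(z)}{\phi_-(z,\lambda)^2}\,dm(z).
\eeq
For example, if $a(z)=z$ and $g\in H^2$, then $Wg=(\lambda g(\lambda))'$.

Let $\gH_s$ be the Sobolev space of functions on $\TT$ with $\sum(1+|k|)^{2s}|\hat f_k|^2<\infty$, and let $\gH_s^+=\gH_s\cap H^2$.

\begin{lem}\label{lem:S}
There is a bounded operator $S_a:\gH_2^+\to\gH_1$ such that $(Wg)(a(\rho\,\cdot))\to S_ag$ in $L^2(\TT)$ as $\rho\to1$. The operator $P_+S_a:\gH_2^+\to\gH_1^+$ is Fredholm of index zero. It depends holomorphically on $a$, as $a$ varies among the Jordan polynomials in the span of $z^{-M},\dots,z^M$.
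\end{lem}

\beginpf
The Laurent polynomial
\[
b(z,\zeta)=\frac{a(z)-a(\zeta)}{z-\zeta}
\]
has no zeros on $\TT^2$. Taking $\zeta$ just inside $\TT$, we see that its winding number in $z$ is zero. By symmetry the same is true in $\zeta$, so $\log b$ is analytic near $\TT^2$. Let $\ell(z,\zeta)$ be the part of its Laurent series that contains the negative powers of $z$. For $\zeta$ just inside $\TT$, uniqueness of the factorisation \eqref{eq:WH} gives
\[
\phi_-(z,a(\zeta))=(1-\zeta/z)\,e^{\ell(z,\zeta)}.
\]
Expand
\[
e^{-2\ell(z,\zeta)}=E_0(\zeta)+E_1(\zeta)(1-\zeta/z)+E_2(z,\zeta)(1-\zeta/z)^2,
\]
where $E_0(\zeta)=e^{-2\ell(\zeta,\zeta)}$, $E_1$ is analytic near $\TT$, and $E_2$ is analytic near $\TT^2$. For $g\in H^2$, Cauchy's formula now shows that
\beq\label{eq:S}
(Wg)(a(\zeta))=E_0(\zeta)\,(\zeta g(\zeta))'+E_1(\zeta)g(\zeta)+\int_\TT g(z)E_2(z,\zeta)\,dm(z).
\eeq
We define $S_ag$ to be the right-hand side, taken on $\TT$.

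The last two terms in \eqref{eq:S} are compact operators from $\gH_2^+$ to $\gH_1$. The map $g\mapsto(\zeta g)'$ is an isomorphism of $\gH_2^+$ onto $\gH_1^+$. The Toeplitz operator with symbol $E_0$ is invertible on $\gH_1^+$, because $E_0$ has a smooth logarithm. Hence $P_+S_a$ is Fredholm of index zero. Finally, $\ell$ depends holomorphically on the coefficients of $a$, and therefore so do $E_0$, $E_1$ and $E_2$.
\endpf

\begin{defn}
A Jordan polynomial $a$ is \emph{regular} if $P_+S_a$ is invertible.
\end{defn}

\begin{lem}\label{lem:dense}
Every Jordan polynomial is a limit of regular Jordan polynomials of bounded degree.
\end{lem}

\beginpf
The polynomial $z$ is regular, since $S_zg=(\zeta g)'$.

Any Jordan polynomial $a$ can be joined to $z$ by a path of positively oriented Jordan symbols that is continuous in $C^2(\TT)$. Indeed, write $a=\chi\circ\tau$, where $\chi:\DD\to U$ is conformal and $\tau$ is an analytic diffeomorphism of $\TT$. Deform $\tau$ to the identity by linear interpolation of its lift. Then deform $\chi$ to an affine map through the functions $\chi(0)+(\chi(sz)-\chi(0))/s$, and this affine map to $z$.

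Replace each point of the path by its $M$th Fourier partial sum. For large $M$ this gives a path of Jordan polynomials from $a$ to $z$ in the span of $z^{-M},\dots,z^M$. The Jordan polynomials form an open subset of this span. By Lemma~\ref{lem:S} and the analytic Fredholm theorem, the regular ones are dense in the component that contains $z$ and $a$.
\endpf

\begin{lem}\label{lem:right}
Let $a$ be regular. Then there is a linear map $L$, taking functions analytic near $\ol U$ to the disc algebra, such that
\[
WLf=f,\qquad \|Lf\|_\infty\le C\|f\|_{C^1(\Gamma)}.
\]
\end{lem}

\beginpf
Put $Lf=(P_+S_a)^{-1}P_+(f\circ a)$. The estimate is clear, as $\gH_2\subset C(\TT)$.

Let $v=WLf-f$, and let $\sum v_k\zeta^k$ be the Laurent series of $v\circ a$ in $\rho_0<|\zeta|<1$. The $v_k$ are the Fourier coefficients of $S_aLf-f\circ a$, so $v_k=0$ for $k\ge0$. By Green's formula,
\[
\int_{U_\rho}|v'|^2\,dA=\frac1{2i}\oint_{\Gamma_\rho}\ol v\,dv=\pi\sum_{k<0}k|v_k|^2\rho^{2k}\le0 .
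\]
Hence all the $v_k$ vanish, and $v=0$.
\endpf

\section{Perturbations with prescribed eigenvalues}
\label{sec:5}

We keep the notation of Section~\ref{sec:4}. The eigenvalues that we wish to prescribe will be the zeros of a high power of a finite Blaschke product $B$ on $U$. The moment conditions \eqref{eq:moments} are used only in the next lemma, where they ensure that this power decays more slowly than $\zeta^n$ as one moves inwards from $\Gamma$.

\begin{lem}\label{lem:B}
Let $a$ be a Jordan polynomial, $\nu\in\gM(a)$ and $0<\varepsilon<\frac12$. Then there are points $\lambda_1,\dots,\lambda_l\in U$, not necessarily distinct, and a function $B$, analytic near $\ol U$ and unimodular on $\Gamma$, whose zeros in $U$ are exactly these points, such that
\[
d\Big(\frac1l\sum_{i=1}^l\delta_{\lambda_i},\,\nu\Big)<\varepsilon
\]
and, if $\rho_0$ is close enough to $1$,
\beq\label{eq:B}
|B(a(\zeta))|\ge|\zeta|^{(1+2\varepsilon)l}\qquad(\rho_0\le|\zeta|\le1).
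\eeq
\end{lem}

\beginpf
Let $\Phi:U\to\DD$ be conformal. It is analytic and univalent near $\ol U$, since $\Gamma$ is an analytic curve. Write $\Phi(a(e^{it}))=e^{i\tau(t)}$. The image of $\mu_a$ under $\Phi$ is $p\,dm$, where
\[
p(e^{i\tau(t)})=1/\tau'(t)
\]
is positive and continuous. Let $\sigma$ be the image of $\nu$ under $\Phi$. By \eqref{eq:moments} and Runge's theorem, $\int w^k\,d\sigma=\int w^kp\,dm$ for all $k\ge0$.

Let $\gP(w,\xi)=(1-|w|^2)/|\xi-w|^2$ be the Poisson kernel. Expanding it in powers of $w$ and $\ol w$, we find that for $s<1$
\[
\int\gP(sw,\xi)\,d\sigma(w)=\int_\TT\gP(sw,\xi)\,p(w)\,dm(w).
\]
The right-hand side tends to $p(\xi)$, uniformly on $\TT$, as $s\to1$. Fix $s$ near $1$, and approximate the image of $\sigma$ under $w\mapsto sw$ by a measure $\frac1l\sum\delta_{w_i}$ with $|w_i|\le s$. In this way we can arrange that the points $\lambda_i=\Phi^{-1}(w_i)$ have the first required property and that
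\[
\frac1l\sum_{i=1}^l\gP(w_i,\xi)\le(1+\varepsilon)\,p(\xi)\qquad(\xi\in\TT).
\]

Set $B=\prod_i(\Phi-w_i)/(1-\ol{w_i}\Phi)$. By the Cauchy--Riemann equations, at $r=1$ we have
\[
r\frac{\partial}{\partial r}\log|B(a(re^{it}))|=\frac d{dt}\arg B(a(e^{it}))=\tau'(t)\sum_i\gP(w_i,e^{i\tau(t)})\le(1+\varepsilon)l .
\]
By continuity, the left-hand side is at most $(1+2\varepsilon)l$ for $r$ near $1$. Integration gives \eqref{eq:B}.
\endpf

Next we study the characteristic polynomial. For $h\in C(\TT)$ and $\lambda\in U$, put
\beq\label{eq:F}
F_n(h,\lambda)=(-1)^n\phi_+(0,\lambda)^2\,\frac{D_n(a+h-\lambda)}{D_{n+1}\big((a+h-\lambda)/z\big)}
\eeq
whenever the denominator is non-zero. The factor $\phi_+$ is always that of the unperturbed symbol. The zeros of $F_n(h,\cdot)$ are eigenvalues of $T_n(a+h)$, with the same multiplicities.

\begin{lem}\label{lem:F}
Fix $\rho\in[\rho_0,1)$ and $\gamma\in(0,1)$. There are constants $C,\delta>0$ such that the following holds for all large $n$. If $\|h\|_\infty\le\delta$, then $F_n(h,\cdot)$ is analytic near $\ol{U_\rho}$. For $\lambda\in\ol{U_\rho}$ we have
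\beq\label{eq:F0}
|F_n(0,\lambda)|\le C\rho^{\gamma n}
\eeq
and
\beq\label{eq:F1}
F_n(h,\lambda)=F_n(0,\lambda)-W(z^{n-1}h)(\lambda)+N_n(h,\lambda),
\eeq
where $N_n(0,\lambda)=0$ and, for $\|h\|_\infty,\|h'\|_\infty\le\delta$,
\beq\label{eq:N}
|N_n(h,\lambda)-N_n(h',\lambda)|\le C\big(\rho^{\gamma n}+\|h\|_\infty+\|h'\|_\infty\big)\|h-h'\|_\infty .
\eeq
\end{lem}

\beginpf
Write $\phi=(a-\lambda)/z$ and $T=T_{n+1}(\phi)$, and suppress $\lambda$ in $\phi_\pm$. By \eqref{eq:GF}, the inverses of $T+T_{n+1}(h/z)$ are uniformly bounded for large $n$, small $h$ and $\lambda\in\ol{U_\rho}$. This gives the analyticity. By Cramer's rule,
\[
F_n(h,\lambda)=\phi_+(0)^2\,\big\langle\big(T+T_{n+1}(h/z)\big)^{-1}z^n,\,1\big\rangle .
\]

Let $y=T^{-1}z^n$, a polynomial of degree at most $n$. We compare it with
\[
y^\infty=\frac{z^n}{\phi_+(0)\,\phi_-}.
\]
By \eqref{eq:WH} and \eqref{eq:zeros}, the coefficient of $z^{-k}$ in $1/\phi_-$ is $O(\rho^{\gamma k})$, uniformly in $\lambda$. So the constant term of $y^\infty$ is $O(\rho^{\gamma n})$, and so is $\|y^\infty-P_+y^\infty\|_2$. Moreover $\phi y^\infty=z^n\phi_+/\phi_+(0)$, whose projection onto $K_{z^{n+1}}$ is $z^n$. It follows that $\|TP_+y^\infty-z^n\|_2\le C\rho^{\gamma n}$, and hence that
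\beq\label{eq:y}
\|y-y^\infty\|_2\le C\rho^{\gamma n}.
\eeq
Since $F_n(0,\lambda)=\phi_+(0)^2y(0)$, this proves \eqref{eq:F0}.

The matrix $T$ is symmetric about its antidiagonal, so the first row of $T^{-1}$ is its last column read backwards. Therefore the derivative of $F_n$ at $h=0$ is
\[
h\mapsto-\phi_+(0)^2\big\langle T^{-1}T_{n+1}(h/z)\,y,\,1\big\rangle=-\phi_+(0)^2\int_\TT h\,z^{-n-1}y^2\,dm .
\]
If $y$ is replaced by $y^\infty$, this becomes $-W(z^{n-1}h)(\lambda)$. By \eqref{eq:y}, the error is a linear functional of $h$ of norm at most $C\rho^{\gamma n}$. The second derivative of $F_n$ with respect to $h$ is uniformly bounded, because the inverses are. This proves \eqref{eq:F1} and \eqref{eq:N}.
\endpf

We can now prove the main perturbation result.

\begin{thm}\label{thm:perturb}
Let $a$ be a regular Jordan polynomial, $\nu\in\gM(a)$ and $0<\varepsilon<\frac12$. Then there is a $q<1$ such that, for every sufficiently large $n$, some Laurent polynomial $h_n=\sum_{|k|<n}c_kz^k$ with $|c_k|\le q^n$ satisfies
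\[
d\big(\nu_n(a+h_n),\nu\big)<6\varepsilon .
\]
\end{thm}

\beginpf
Take $B$ from Lemma~\ref{lem:B}, and fix $\rho_0$ so that \eqref{eq:B} holds. In particular, the zeros of $B$ lie in $U_{\rho_0}$. Put
\[
k_n=\lfloor(1-2\varepsilon)n/l\rfloor,\qquad Q_n=B^{k_n},\qquad\beta=1-4\varepsilon^2 .
\]
Then
\beq\label{eq:Q}
|Q_n|\ge\rho^{\beta n}\quad\hbox{on }\Gamma_\rho\qquad(\rho_0\le\rho<1).
\eeq
Fix $\gamma\in(\beta,1)$, and then fix $\rho\in(\rho_0,1)$ so close to $1$ that
\beq\label{eq:rho}
\rho_0^{\gamma-\beta}<\rho^\beta .
\eeq
Constants below may depend on all these choices, but not on $n$.

\medskip
(i) \emph{Reduction modulo $Q_n$.} For $f$ analytic near $\ol{U_\rho}$, let $R_nf$ be $Q_n$ times the sum of the principal parts of $f/Q_n$ at the zeros of $Q_n$. Then $R_n$ is a projection onto a finite-dimensional space $\gK_n$ of functions analytic near $\ol U$. Moreover, $R_nf=0$ exactly when $Q_n$ divides $f$ in $U_\rho$. We give $\gK_n$ the norm of $C^1(\Gamma)$.

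For $\lambda\in\Gamma$ and $\rho_0\le r\le\rho$ we have
\[
(R_nf)(\lambda)=\frac{Q_n(\lambda)}{2\pi i}\oint_{\Gamma_r}\frac{f(w)\,dw}{Q_n(w)(\lambda-w)} .
\]
Since $|Q_n|=1$ and $|Q_n'|\le Cn$ on $\Gamma$, it follows from \eqref{eq:Q} that
\beq\label{eq:R}
\|R_nf\|\le Cn\,r^{-\beta n}\max_{\Gamma_r}|f| .
\eeq
We use this first with $r=\rho_0$. Lemma~\ref{lem:F}, applied with $\rho_0$ in place of $\rho$, gives
\beq\label{eq:init}
\|R_nF_n(0,\cdot)\|\le\eta_n:=C_0\,n\,\rho_0^{(\gamma-\beta)n}.
\eeq

\medskip
(ii) \emph{A fixed point.} For $f\in\gK_n$, put $h_f=z^{1-n}Lf$, with $L$ as in Lemma~\ref{lem:right}. Then
\[
\|h_f\|_\infty\le C\|f\|,\qquad R_nW(z^{n-1}h_f)=R_nf=f .
\]
For large $n$ we may apply Lemma~\ref{lem:F} to $h_f$ whenever $\|f\|\le2\eta_n$. By \eqref{eq:F1}, the equation $R_nF_n(h_f,\cdot)=0$ is then equivalent to
\beq\label{eq:fix}
f=R_nF_n(0,\cdot)+R_nN_n(h_f,\cdot).
\eeq
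By \eqref{eq:N}, and \eqref{eq:R} with $r=\rho$, the right-hand side of \eqref{eq:fix} is a Lipschitz function of $f$ on the ball $\|f\|\le2\eta_n$, with constant at most
\[
Cn\,\rho^{-\beta n}\big(\rho^{\gamma n}+\eta_n\big).
\]
This tends to zero, by \eqref{eq:rho} and the inequality $\gamma>\beta$. In view of \eqref{eq:init}, for large $n$ the right-hand side is a contraction of the ball into itself. So \eqref{eq:fix} has a solution $f$ with $\|f\|\le2\eta_n$.

\medskip
(iii) \emph{Conclusion.} Let $h_n$ be the part of the Fourier series of $h_f$ with $|k|<n$. Its coefficients are at most $C\eta_n$ in modulus, and $T_n(a+h_n)=T_n(a+h_f)$. Since $Q_n$ divides $F_n(h_f,\cdot)$, every zero of $Q_n$ is an eigenvalue of this matrix, with at least the same multiplicity. Thus
\[
\nu_n(a+h_n)\ge\frac{k_nl}{n}\cdot\frac1l\sum_{i=1}^l\delta_{\lambda_i}.
\]
It follows that $d(\nu_n(a+h_n),\nu)<\varepsilon+2(1-k_nl/n)$, which is less than $6\varepsilon$ for large $n$.
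\endpf

\section{Limit distributions for generic symbols}
\label{sec:6}

The perturbations in Theorem~\ref{thm:perturb} are exponentially small, so they tend to zero in a wide range of topologies.

\begin{defn}
A Fr\'echet space $\gA$ of functions on $\TT$ is \emph{admissible} if it is continuously embedded in $C^2(\TT)$, the Laurent polynomials form a dense subspace of it, and every continuous seminorm $p$ on $\gA$ satisfies $p(z^k)\le e^{o(|k|)}$ as $|k|\to\infty$.
\end{defn}

Examples are $C^s(\TT)$ for $s=2,3,\dots,\infty$, and the spaces defined by
\beq\label{eq:weight}
\sum_{k\in\ZZ}|\hat a_k|\,\omega(|k|)<\infty,\qquad\hbox{where}\quad\omega(k)\ge(1+k)^2,\quad\log\omega(k)=o(k).
\eeq
The Jordan symbols in $\gA$ form an open set $\gJ$, which is therefore a Baire space.

\begin{thm}\label{thm:generic}
Let $\gA$ be admissible and let $\Sigma\subset\NN$ be infinite. Then there is a residual set of symbols $a\in\gJ$ with the following properties:
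\begin{enumerate}[(i)]
\item $a$ continues neither inwards nor outwards;
\item $\Lim(a)=\gM(a)$, and every $\nu\in\gM(a)$ is the limit of $\nu_n(a)$ along a subsequence of $\Sigma$.
\end{enumerate}
\end{thm}

\beginpf
(i) Given $C>0$ and $0<q<1$, the set of $a\in\gA$ with $|\hat a_{-k}|\le Cq^k$ for all $k\ge1$ is closed. It has empty interior, because $3Cq^kz^{-k}\to0$ in $\gA$. The symbols that continue inwards lie in a countable union of such sets, and the same argument applies to continuation outwards.

(ii) Choose a countable set of compactly supported probability measures that is $d$-dense among all of them. For $\sigma$ in this set, rational $r>0$ and $N\in\NN$, let
\begin{align*}
E(\sigma,r)&=\{a\in\gJ:\ d(\nu,\sigma)\le r\hbox{ for some }\nu\in\gM(a)\},\\
O(\sigma,r,N)&=\{a\in\gJ:\ d(\nu_n(a),\sigma)<2r\hbox{ for some }n\in\Sigma,\ n\ge N\}.
\end{align*}
The second set is open, as eigenvalues depend continuously on the matrix.

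The first set is closed in $\gJ$. Indeed, suppose that $a_j\to a$ in $\gJ$, and let $\nu^{(j)}\in\gM(a_j)$. Any weak limit point of $(\nu^{(j)})$ satisfies \eqref{eq:moments}. It is supported on $\ol{U_a}$, since each compact subset of $\CC\setminus\ol{U_a}$ eventually lies outside $\ol{U_{a_j}}$. Hence it belongs to $\gM(a)$.

We claim that the interior of $E(\sigma,r)$ is contained in the closure of $O(\sigma,r,N)$. By Lemma~\ref{lem:dense}, the Laurent polynomials $a$ for which $a(z)$ or $a(1/z)$ is regular are dense in $\gJ$. Let such an $a$ lie in $E(\sigma,r)$, and take $\nu\in\gM(a)$ with $d(\nu,\sigma)\le r$. Apply Theorem~\ref{thm:perturb} with $6\varepsilon<r$, after a transposition if necessary. Then $a+h_n\to a$ in $\gA$, by admissibility, and $a+h_n\in O(\sigma,r,N)$ for all large $n\in\Sigma$. This proves the claim.

The boundary of a closed set is nowhere dense, and so is the boundary of an open set. Hence each set $E(\sigma,r)\setminus O(\sigma,r,N)$ is nowhere dense. Let $a\in\gJ$ avoid all these countably many sets, and let $\nu\in\gM(a)$. Given $r$, choose $\sigma$ with $d(\nu,\sigma)\le r$. Then $a\in O(\sigma,r,N)$ for every $N$, so $d(\nu_n(a),\nu)<3r$ for infinitely many $n\in\Sigma$. Together with Corollary~\ref{cor:necessary}, this completes the proof.
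\endpf

The set $\gM(a)$ is always large. Let $a\in C^2(\TT)$ be a Jordan symbol, let $\lambda\in U_a$, and let $\omega_\lambda$ be harmonic measure for $U_a$ at $\lambda$. By the Kellogg--Warschawski theorem \cite[Chapter~3]{pommerenke}, $\omega_\lambda$ has a bounded density with respect to arc length, and hence with respect to $\mu_a$. Consequently
\[
t\,\delta_\lambda+\mu_a-t\,\omega_\lambda\in\gM(a)
\]
for all small $t>0$, and we obtain the following.

\begin{cor}
Widom's conjecture fails for a residual set of Jordan symbols in $C^\infty(\TT)$, and in each of the spaces \eqref{eq:weight}. For such a symbol the eigenvalues are canonically distributed along one subsequence, while for every $\lambda\in U_a$ there is another subsequence whose limit distribution has an atom at $\lambda$.
\end{cor}

\section{Random symbols}
\label{sec:7}

The symbols just obtained are typical in the sense of category, but not in the sense of measure. Let $(\xi_k)_{k\in\ZZ}$ be independent and uniformly distributed in $\DD$. Let $\varepsilon_k>0$ satisfy
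\[
\sum_{k\in\ZZ}|k|\,\varepsilon_k<\infty,\qquad\lim_{|k|\to\infty}\varepsilon_k^{1/|k|}=1 ;
\]
for instance, $\varepsilon_k=\varepsilon e^{-\sqrt{|k|}}$.

\begin{thm}\label{thm:random}
For every $a_0\in C^1(\TT)$, the eigenvalues of $T_n(a)$, where $a=a_0+\sum_k\varepsilon_k\xi_kz^k$, are almost surely canonically distributed.
\end{thm}

\beginpf
Fix $\lambda\in\CC$ and $\kappa\ge1$, and let $n>2\kappa$. The variable $\xi_{\kappa-n}$ occurs in exactly $\kappa$ entries of $T_n(a-\lambda)$, which form one diagonal. Hence $D_n(a-\lambda)$ is a polynomial in $\xi_{\kappa-n}$ of degree at most $\kappa$. Its coefficient of degree $\kappa$ is
\[
\pm\,\varepsilon_{\kappa-n}^\kappa\,D_{n-\kappa}\big(z^{-\kappa}(a-\lambda)\big),
\]
and does not involve $\xi_{\kappa-n}$. Conditionally on the other variables, the inequality
\[
|D_n(a-\lambda)|<(\varepsilon_{\kappa-n}/n)^\kappa\,\big|D_{n-\kappa}\big(z^{-\kappa}(a-\lambda)\big)\big|
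\]
forces $\xi_{\kappa-n}$ to lie within $1/n$ of one of $\kappa$ given points. Its probability is therefore at most $\kappa/n^2$.

By the Borel--Cantelli lemma, almost surely this inequality holds for only finitely many $n$, for every $\kappa\ge1$ and every $\lambda\in\QQ+i\QQ$. The same is true of the transposed inequalities. Now let $\lambda\in\QQ+i\QQ$ lie off $a(\TT)$, and take $\kappa$ to be the winding number of $a$ about $\lambda$. Then \eqref{eq:GF} and \eqref{eq:upper} show that $u_n(\lambda)\to u_a(\lambda)$. Since $a\in C^1(\TT)$, its range has zero area, and Lemma~\ref{lem:pot} gives $\Lim(a)=\{\mu_a\}$.
\endpf

Two questions remain. When the curve $a(\TT)$ encloses several components with non-zero winding number, Theorem~\ref{thm:limsup} provides a good subsequence for each of them, but we do not know whether one subsequence can serve them all. Nor do we know whether, under Widom's hypothesis, the convergence $\nu_n(a)\to\mu_a$ always holds along a set of integers of density one.

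\end{document}
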